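\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,framed}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\cS}{\mathcal S}
\newcommand{\q}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\lab}{\mathfrak l}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bx}{\mathbf x}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{The conformal structure of nonorientable Brownian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
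\maketitle

\begin{abstract}
We identify the scaling limit of Boltzmann bipartite quadrangulations of any closed nonorientable surface. It is a $\sqrt{8/3}$-Liouville quantum gravity surface whose conformal class follows Polyakov's measure on the moduli space of Klein surfaces. For the Klein bottle, the modulus has density proportional to $s^{-3/2}\eta(2is)$. The proof goes through a characterization: up to a constant factor, Polyakov's measure is the only measure on metric surfaces of the given topology with the spatial Markov property of random maps.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Large random quadrangulations of the sphere converge to the Brownian sphere \cite{LG13,Mie13}, and those of an orientable surface converge to a Brownian surface of the same topology \cite{BM22}. These theorems rest on bijections with labeled one-face maps. Chapuy and Do{\l}\k{e}ga \cite{CD17} found such a bijection on nonorientable surfaces. Bettinelli \cite{Bet22} recast it in terms of level loops and extended it to general maps, with nonorientable Brownian surfaces as a declared goal. The bijection gives the limit of the distances to one point. We know of no published result on the limit of the whole metric space.

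Physics predicts much more than the existence of a limit. According to Polyakov \cite{Pol81}, a random surface consists of a conformal class and a Liouville field, and the law of the conformal class involves a Faddeev--Popov, or ghost, determinant. Nonorientable surfaces have long been part of this picture \cite{HM90}. Precise conjectures were stated for the torus in \cite{DRV16} and for higher orientable genus in \cite{GRV19}.

The sphere and the disk have no moduli, and for them the prediction is a theorem \cite{MS21,Cer21,AHS24}. Ang, Remy and Sun \cite{ARS22} proved it for the annulus, by reading the single modulus from the law of the boundary lengths. The survey \cite{HS25} lists the other topologies as open and announces a project of Baverez, Jego, Sun and Wu on this question. Here we prove the prediction for every closed nonorientable surface.

\subsection{First definitions}

\begin{framed}
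Throughout, $\cS$ is a closed connected nonorientable surface. Its \emph{type} is the number $h\in\{\frac12,1,\frac32,\dots\}$ such that its Euler characteristic is $2-2h$.
\end{framed}

Maps are rooted at an oriented corner. By \cite{BC86}, the number of rooted bipartite quadrangulations of $\cS$ with $n$ faces is asymptotic to
\begin{equation}\label{BC}
p_h\,n^{5(h-1)/2}\,12^n,\qquad p_h>0.
\end{equation}

We set $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$, so that $Q/\gamma=5/4$ and $1+6Q^2=26$. Let $g$ be a smooth metric on $\cS$, with volume $v_g$, Gauss curvature $\kappa_g$ and Laplacian $\Delta_g\ge0$. Let $\phi_0$ be the Gaussian free field (GFF) with zero mean and covariance $2\pi\Delta_g^{-1}$. The \emph{Liouville measure} is
\[
\LF_g(F)=\Big(\frac{\det'\Delta_g}{v_g(\cS)}\Big)^{-1/2}\int_\R \mathbb E\Big[F(c+\phi_0)\,e^{-\frac Q{2\pi}\int\kappa_g(c+\phi_0)\,dv_g}\Big]\,dc ,
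\]
where $\det'$ is the zeta-regularized product of the nonzero eigenvalues. In a chart where $g=e^{2\omega}|dz|^2$, the field $\phi+Q\omega$ defines a Liouville quantum gravity (LQG) area measure and metric \cite{RV14,GM21}. We thus obtain a measure $\mu_\phi$ and a length metric $d_\phi$ on $\cS$.

A \emph{conformal} map is one that preserves unoriented angles. The conformal class of $g$ is encoded by the rotation $J$ through a right angle, a field of endomorphisms twisted by the local orientation. Its variations are the sections of the bundle $E$ of twisted endomorphisms that anticommute with $J$. Let $P\xi=\mathcal L_\xi J$ be the variation produced by a vector field $\xi$. Then $\ker P$ is the Lie algebra of the compact group $\mathrm{Aut}(g)$ of conformal automorphisms, and $\ker P^*$ is the tangent space to the moduli space $\mathcal M$ of conformal classes. The $L^2(g)$ products therefore give a Haar measure on $\mathrm{Aut}(g)$ and a volume form $d\tau$ on $\mathcal M$. Choosing a metric $g_\tau$ in each class, we define \emph{Polyakov's measure}
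\[
\bP=\int_{\mathcal M}\frac{\det'(P^*P)^{1/2}}{\mathrm{vol}(\mathrm{Aut}(g_\tau))}\,\LF_{g_\tau}\,d\tau .
\]
We view it as a measure on the spaces $(\cS,d_\phi,\mu_\phi)$. As such, it does not depend on the choice of the $g_\tau$ (see Lemma~\ref{weyl}). Adding $c$ to the field multiplies areas by $e^{\gamma c}$ and distances by $e^{\gamma c/4}$. Hence $\bP$ is the product of $a^{5(h-1)/2-1}da$, for the total area $a$, and a measure $\bP_1$ on surfaces of unit area.

\subsection{Aim of the paper}

\begin{thm}\label{main}
The measure $\bP_1$ is finite. Fix $0<a<b$, and draw a rooted bipartite quadrangulation of $\cS$ with $n\in[aN,bN]$ faces, with probability proportional to $12^{-n}$. Multiply its graph metric by $c_\star n^{-1/4}$ and give each vertex $v$ the mass $\deg(v)/4n$. As $N\to\infty$, this space converges in law, for the Gromov--Hausdorff--Prokhorov topology, to $(\cS,d_\phi,\mu_\phi)$ under $\bP_1/|\bP_1|$. The limiting space determines its conformal class and its field.
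\end{thm}

The constant $c_\star$ does not depend on $\cS$ and only reflects the normalization of the LQG metric. We call the limit the \emph{Brownian $\cS$}.

\begin{corol}\label{laws}
Take the metrics $g_\tau$ of constant curvature. Given its conformal class, the field of the Brownian $\cS$ is $\phi_0-\frac1\gamma\log\mu_{\phi_0}(\cS)$, where the law of $\phi_0$ is weighted by $\mu_{\phi_0}(\cS)^{-5(h-1)/2}$. The conformal class has the following law.
\begin{enumerate}[label=(\textit{\roman*})]
\item For the projective plane, it is the round one.
\item For the Klein bottle, it is that of $\R^2/\langle(x,y)\mapsto(x+s,-y),\,(x,y)\mapsto(x,y+1)\rangle$, where $s>0$ has density
\[
\frac1{2\pi}\sqrt{\frac32}\;s^{-3/2}\,\eta(2is),\qquad \eta(iy)=e^{-\pi y/12}\prod_{n\ge1}(1-e^{-2\pi ny}).
\]
\item For $h>1$ and $g_\tau$ hyperbolic, its density with respect to the Weil--Petersson Riemannian volume is proportional to
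$\det(P^*P)^{1/2}\,(\det'\Delta)^{-1/2}\;\mathbb E\big[\mu_{\phi_0}(\cS)^{-5(h-1)/2}\big]$.
\end{enumerate}
\end{corol}

The core of the paper is the following characterization. Informally, a measure on metric surfaces is \emph{Markov} if the disks cut out by metric balls are free Brownian disks, independent of the rest of the surface given their perimeters. The precise statement is Definition~\ref{defmarkov}.

\begin{thm}\label{charac}
Every Markov measure on metric surfaces homeomorphic to $\cS$ is a multiple of $\bP$.
\end{thm}

Two limitations should be noted. The number of faces in Theorem~\ref{main} is random, although the window $[aN,bN]$ may be arbitrarily narrow; we do not treat a deterministic size. We also do not compute the ratio between $p_h$ and $|\bP_1|$. On the other hand, no step requires $\cS$ to be nonorientable, and the proof applies equally to orientable surfaces of positive genus.

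\medskip
The nonorientable bijection orients its level loops by a global procedure, which makes the metric hard to follow through it. We use it for only two estimates, neither of which depends on these orientations. The limit is then identified by deforming the boundary parametrization of one Brownian disk inside the surface. This moves the conformal class, and the ghost determinant appears as the divergence of the motion.

The closest earlier idea is that of Baverez and Jego \cite{BJ25}, who obtained the ghost contribution from the action of conformal deformations on the welding of an SLE loop. Resampling disks cut out by metric balls goes back to \cite{MS21,LG19}. Our estimates use the scheme decomposition of \cite{CMS09,Bet10}, and the link between short cycles and labels on the scheme was used for the torus by Guitter \cite{Gui10}. Other borrowings are credited where they occur.

Section~\ref{secmaps} contains the two estimates. Section~\ref{secdisk} recalls what we need about Brownian disks and defines the Markov property, which Section~\ref{seclim} establishes for subsequential limits. Theorem~\ref{charac} is proved in Section~\ref{secfield} for the field and in Section~\ref{secmod} for the modulus. Three lemmas on determinants are proved in Appendix~\ref{app}.

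\section{Two estimates on labeled unicellular maps}\label{secmaps}

Let $\bB_N$ give the mass $N^{-5(h-1)/2}\,12^{-n}/8n$ to each rooted bipartite quadrangulation of $\cS$ with $n$ faces. An unrooted map is thus weighted by the inverse of its number of automorphisms. We call $n/N$ the \emph{area} of the map. In this section, distances are not rescaled. The constants $c$, $C$ may change from line to line.

\subsection{The encoding}

A \emph{labeled unicellular map} is a rooted one-face map $\fu$ of $\cS$ with integer labels $\lab$ that vary by at most $1$ along each edge. We use the following facts from \cite{CD17} and \cite[Sections 2--4]{Bet22}.

Rooted bipartite quadrangulations $\q$ with $n$ faces and a distinguished vertex $v^\bullet$ are in two-to-one correspondence with labeled unicellular maps with $n$ edges and minimal label $1$. The two maps are drawn on the same surface and meet only at vertices. The vertices of $\fu$ are those of $\q$ except $v^\bullet$, and the labels are the distances to $v^\bullet$. Corners labeled $1$ are linked in $\q$ to $v^\bullet$. In a maximal run of consecutive corners with labels at least $i\ge2$, all the corners labeled $i$ are linked to the same one of the two corners that bound the run.

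Following these links from two corners $x$, $y$ until they merge, we get
\begin{equation}\label{dist}
d_\q(x,y)\le\lab(x)+\lab(y)-2\min_{[x,y]}\lab+2 .
\end{equation}

The \emph{core} of $\fu$ is what remains after repeatedly erasing leaves. Now mark $j\in\{1,2\}$ oriented corners of $\fu$, the first being the root. Repeatedly erase the unmarked leaves, then smooth out the unmarked vertices of degree $2$. This gives one of finitely many maps $\Gamma$. By Euler's formula, its numbers of vertices and edges satisfy
\begin{equation}\label{euler}
\mathsf e-\mathsf v=2h-1,\qquad \mathsf v\le4h-2+2j .
\end{equation}
We recover $\fu$ by replacing the edges of $\Gamma$ with paths, called \emph{branches}, and grafting a tree in every corner (a marked corner is first split at the mark).

Give each edge of $\fu$ the weight $1/12$. Labeled trees then have total weight $2$. Up to a constant factor depending on $\Gamma$, the trees are independent critical geometric Galton--Watson trees, and the label increments on all edges are independent and uniform in $\{-1,0,1\}$, subject to summing to zero along cycles.

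\subsection{Tightness}

We call $\q$ \emph{$H$-regular} if, for some choice of the root and of $v^\bullet$, the labels $\lab_0,\dots,\lab_{2n}$ of the successive corners satisfy $|\lab_i-\lab_j|\le HN^{1/4}(|i-j|/N)^{2/9}$.

\begin{lem}\label{holder}
For $0<a<b$, we have $\sup_N\bB_N(a\le\area\le b,\ \q\text{ is not $H$-regular})\to0$ as $H\to\infty$.
\end{lem}

\begin{proof}
It suffices to show that the labeled unicellular maps with at most $bN$ edges that violate the inequality have weight at most $\eps(H)N^{(5h-1)/2}$, with $\eps(H)\to0$. Fix $\Gamma$ (with $j=1$), a spanning tree $T$ of $\Gamma$, and the lengths $m_e$ of the branches. Cut each branch into two halves. The contour splits into a bounded number of pieces, each being a single tree or one side of a half-branch with its trees. One piece must violate the inequality, with $cH$ in place of $H$, within its first $2bN$ steps.

Condition on the trees and on the increments of this piece. Each of the $2h$ branches outside $T$ has a half that is still free. So the cycles close up with probability at most $C\prod_{e\notin T}m_e^{-1/2}$.

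Without this constraint, the piece is the beginning of the label process of an infinite forest coded by a simple random walk. This process satisfies $\mathbb E|\lab_i-\lab_j|^p\le C_p|i-j|^{p/4}$ for all $p\ge2$. By Kolmogorov's criterion, the violation has probability tending to $0$ as $H\to\infty$, uniformly in $N$. Also, a tree $\mathfrak t$ satisfies $\mathbb E[e^{-|\mathfrak t|/N}]\le e^{-c/\sqrt N}$. So the trees have at most $bN$ edges in total with probability at most $C\exp(-c\sum m_e/\sqrt N)$. We apply the Cauchy--Schwarz inequality to these two events and sum over the $m_e$. This gives $\eps(H)N^{(\mathsf e-h)/2}$, and $\mathsf e\le6h-1$ by \eqref{euler}.
\end{proof}

By \eqref{dist}, the $H$-regular maps with area at most $b$ form a relatively compact family once distances are divided by $N^{1/4}$. Moreover, $m$ consecutive steps of the contour visit at least $m/2-2h$ vertices. Hence, for fixed $\delta\in(0,1)$ and large $N$, in such a map with area at least $a$,
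\begin{equation}\label{vol}
\text{every ball of radius $\delta N^{1/4}$ contains at least $c\,\delta^{9/2}N$ vertices,}
\end{equation}where $c$ depends only on $a$ and $H$.

\subsection{Short noncontractible cycles}

The \emph{systole} $\mathrm{sys}(\q)$ is the least length of a noncontractible cycle, one-sided or two-sided.

\begin{lem}\label{systole}
For $0<a<b$, we have $\displaystyle\lim_{\delta\to0}\limsup_{N\to\infty}\bB_N\big(a\le\area\le b,\ \mathrm{sys}(\q)\le\delta N^{1/4}\big)=0$.
\end{lem}

\begin{proof}
Set $L=N^{1/4}$ and $s=\lceil2\delta L\rceil$. By Lemma~\ref{holder}, it suffices to bound the mass $\beta$ of the $H$-regular maps in the event, for fixed $H$. By \eqref{vol}, such a map has at least $c\delta^{9/2}N$ vertices $v^\bullet$ from which its short cycle lies entirely within distance $s$. The complement of the core is a disk, so the cycle meets the core. For these $v^\bullet$, the core thus carries a label at most $s$.

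Mark a second corner and add any constant in $\{1,\dots,s\}$ to the labels. Let $W$ be the weight of the doubly marked labeled unicellular maps with labels in $[1,CL]$ whose core carries a label at most $2s$. We obtain
\[
\beta N^{5(h-1)/2}\cdot N^2\cdot\delta^{9/2}N\cdot s\le CW,\qquad\text{that is,}\qquad \beta\,\delta^{11/2}L^{10h+3}\le CW .
\]
It remains to prove that $W\le C\delta^6|\log\delta|^CL^{10h+3}$.

The trees with positive labels and root label $i$ have weight $2\big(1-\frac2{(i+1)(i+2)}\big)$ \cite{BDG03}. Up to a bounded factor, a branch is therefore a walk with uniform steps in $\{-1,0,1\}$ that dies at $0$ and survives a visit to $i\ge1$ with probability $r_i=\big(1-\frac2{(i+1)(i+2)}\big)^2$. The sequence $y_i=1/((i+2)(i+3)(i+4))$ is superharmonic for this walk, because
\[
\frac{y_{i-1}+y_i+y_{i+1}}{3y_i}=1+\frac4{(i+1)(i+5)}\le\frac1{r_i}.
\]
So the walk descends from $i'$ to $i\le i'$ with probability at most $C(i/i')^3$. It then visits $i$ at most $3i$ times on average. Hence the branches with end labels $i\le i'$ have weight at most $Ci^4/i'^3$. If $i>2s$, those that visit the label $2s$ have weight at most
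\[
C\,(s/i)^3\,s^4/i'^3=C\,(s/i)^7\,i^4/i'^3 .
\]

Fix $\Gamma$ (with $j=2$), order its vertices by label, and fix the dyadic orders of magnitude $i_1\le\dots\le i_{\mathsf v}$ of the labels. Let $i_*$ be the least of them for a vertex on the core. The corresponding contribution to $W$ is at most
\[
C\min\Big(1,\frac s{i_*}\Big)^7\;i_{\mathsf v}^{\,\mathsf v+\mathsf e}\prod_{m<\mathsf v}\Big(\frac{i_m}{i_{m+1}}\Big)^{m+\mathsf e_m+4\mathsf e_m'} .
\]
Here $\mathsf e_m$ and $\mathsf e'_m\ge1$ count the edges with two ends, respectively exactly one end, among the $m$ lowest vertices. The exponent is at least $5$. It is at least $6$ if one of these vertices is on the core, since then $\mathsf e_m\ge1$ or $\mathsf e_m'\ge2$.

By \eqref{euler}, $\mathsf v+\mathsf e\le10h+3$, and $10h+3\ge6$. Thus $i_{\mathsf v}^{\,\mathsf v+\mathsf e}\le CL^{10h+3}(i_{\mathsf v}/L)^6$. The sums over the scales below $i_*$ converge geometrically, and those above give a power of $\log(CL/i_*)$. Therefore
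\[
W\le CL^{10h+3}\sum_{i_*\text{ dyadic}}\min\Big(1,\frac s{i_*}\Big)^7\Big(\frac{i_*}L\Big)^6\log^C\frac{CL}{i_*}\le C\delta^6|\log\delta|^CL^{10h+3}.\qedhere
\]
\end{proof}

\section{Brownian disks and the Markov property}\label{secdisk}

\subsection{Known results}

Metrics on the closed unit disk $\ol\D$ are always assumed smooth on its double. We define $\LF_g$ on $\ol\D$ as above, with the Neumann Laplacian. A field $\psi$ on $\ol\D$ also has a boundary length measure, which is a function of its boundary trace $\psi_\partial$.

On $\cS$, we define $\LF_g^p$ by $\LF_g(d\phi)\mu_\phi(dp)=\LF^p_g(d\phi)v_g(dp)$. It is obtained by adding a $\gamma$-logarithmic singularity at $p$. On $\ol\D$, we fix three boundary points $w_1,w_2,w_3$ and define $\LF_g^w$ likewise, using boundary length. For the hemisphere metric, let $\bQ_\ell$ be the probability measure obtained by conditioning $\LF^w_g$ on total boundary length $\ell$. With suitable units, the following statements hold.

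\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Under $\bQ_\ell$, the space $(\ol\D,d_\psi,\mu_\psi)$ with its boundary length measure is the free Brownian disk of perimeter $\ell$, and the $w_i$ are three uniform boundary points in cyclic order. The metric induces the usual topology. The boundary measure is a constant times the limit of $\eps^{-2}\mu_\psi$ restricted to the $\eps$-neighborhood of the boundary \cite{MS21,LG19,Cer21,AHS24}.
\item\label{D2} Draw a quadrangulation of the disk with a simple boundary of length $2l$, with probability proportional to $12^{-n}$, where $n$ is its number of inner faces. Multiply distances by $c_\star N^{-1/4}$ and give each vertex the mass $\deg/4N$. If $l/\sqrt N$ has a positive limit, this space converges, with its boundary curve, to a free Brownian disk whose perimeter is proportional to that limit \cite{GM19}. By the exact enumeration \cite{BG09} and Stirling's formula, it has $n$ faces with probability at most $Cl^3n^{-5/2}e^{-cl^2/n}$.
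\item\label{D3} For a field that is locally absolutely continuous with respect to a GFF, the LQG measure and metric are local functions of the field and are covariant under deterministic conformal maps \cite{RV14,GM21}. Conversely, the field is a local function of the measure \cite{BSS23}.
\item\label{D4} Given $\psi$, take a Poisson process of intensity $\lambda\mu_\psi$ and its Voronoi cells for $d_\psi$. As $\lambda\to\infty$, the conditional law of the simple random walk on the cells converges in probability to that of planar Brownian motion stopped at $\partial\D$, modulo time change and uniformly in the starting point \cite[Theorem 1.1]{GMS20}.
\item\label{D5} Almost surely, the Euclidean balls in a compact subset of $\D$ have $\mu_\psi$-mass at least a fixed power of their radius, and $\mu_\psi(B(z,\frac{1-|z|}2))\le C(1-|z|)^\beta$ for some $\beta>0$. This follows from the usual moment bounds for multiplicative chaos \cite{RV14}.
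\end{enumerate}

We say that a random field, or the space it defines, is a \emph{Brownian disk} if its law is absolutely continuous with respect to a mixture of the $\bQ_\ell$. The next lemma also appears in \cite[Section 12]{HWWM26}.

\begin{lem}\label{rigid}
Let $\psi_1$, $\psi_2$ be Brownian disks, coupled arbitrarily. Let $\vartheta$ be a random homeomorphism between open subsets of $\D$ that sends $\mu_{\psi_1}$ to $\mu_{\psi_2}$ and is a local isometry from $d_{\psi_1}$ to $d_{\psi_2}$. Then $\vartheta$ is almost surely conformal.
\end{lem}

\begin{proof}
Couple the Poisson processes of \ref{D4} through $\vartheta$. The cells become uniformly small. So, over any compact subset of the domain of $\vartheta$, the two tessellations and the two walks correspond with probability tending to $1$. By \ref{D4}, $\vartheta$ maps Brownian motion, started from any point and stopped on leaving a small ball, to a time-changed Brownian motion. Hence $u\circ\vartheta$ has the mean value property for each harmonic $u$. Thus $\vartheta$ and $\vartheta^2$ are harmonic, which gives $\partial\vartheta\,\bar\partial\vartheta=0$. By analyticity, one factor vanishes on each component.
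\end{proof}

\subsection{The Markov property}

A \emph{metric surface} is a compact length space $X$ homeomorphic to $\cS$, with a finite measure $\mu$ of full support. Given $\bx\in X^k$ and $r>0$, we set $f=\min_id(\cdot,x_i)-r$. A component $D$ of $\{f>0\}$ is \emph{admissible} if $\{f<0\}$ is connected and, for some $\eps>0$, all loops in the component of $\{f>-\eps\}$ that contains $D$ are contractible in $X$.

Let $K$ be a closed Jordan disk in $X$. Surround it by a nearby Jordan curve, take $r$ small, and take $\bx$ within Hausdorff distance $r/4$ of this curve. This shows that
\begin{equation}\label{cover}
\begin{gathered}
\text{for small $r$, some $k$ and an open set of $\bx$, there is an admissible $D$}\\
\text{that contains $K$ and lies in a prescribed neighborhood of $K$.}
\end{gathered}
\end{equation}
For a measure $\bB$ on metric surfaces, we set $\bN=\bN^{k,r}=\bB(dX)\,\mu^{\otimes k}(d\bx)\sum_{D\text{ admissible}}\delta_D$.

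\begin{defi}[Markov measure]\label{defmarkov}
The measure $\bB$ is \emph{Markov} if it is finite on each set $\{a\le\area\le b\}$, $0<a<b$, and if the following holds for all $k$ and all $r$ in a countable dense set.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Under $\bN$, we have $\mu(\partial D)=0$, and $\ol D$ is the image of a Brownian disk by a homeomorphism that preserves area and is a local isometry in the interior. We then let $\pi$ parametrize $\partial D$ by length, from a uniform point and in a uniform direction.
\item\label{M2} There is a measure on pairs $(X,\bx,D,\pi)$, $(X',\bx',D',\pi')$, with both marginals $\bN$, such that, given the first term, $(D',\pi')$ is a free Brownian disk with the same perimeter as $D$. Moreover, some homeomorphism $X\setminus D\to X'\setminus D'$ preserves area, is a local isometry off $\partial D$, and sends $(\bx,\pi)$ to $(\bx',\pi')$.
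\end{enumerate}
\end{defi}

\section{Subsequential limits are Markov}\label{seclim}

From now on, maps are rescaled as in \ref{D2}. By \eqref{BC} and Lemma~\ref{holder}, the finite measures $\area^2e^{-\area}\,\bB_N$ are tight. Let $\bB$ be a subsequential limit, divided by the weight $\area^2e^{-\area}$. It is carried by length spaces, whose measure has full support by \eqref{vol}. Under $\bB$, the area is distributed as $\frac{p_h}8a^{5(h-1)/2-1}da$.

\begin{prop}\label{markov}
The measure $\bB$ is carried by metric surfaces and is Markov.
\end{prop}

We fix a countable dense set of radii $r$ for which $\mu(f=0)=0$ almost everywhere, for all $k$. This excludes only countably many radii.

\subsection{Holes}

Given $k$ vertices $\bx$ of $\q$, let $Y$ be the union of the closed faces incident to a vertex at distance less than $r$ from $\bx$. A \emph{hole} is a component of $\cS\setminus Y$. If a hole is an open disk, cutting along its boundary yields a quadrangulation with a simple boundary, of length $2l$ say, which we call its \emph{filling}. Replacing the filling by any other one with the same $l$ changes neither $Y$ nor the surface. Therefore, under
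\[
\bN_N=\bB_N(d\q)\,\mu^{\otimes k}(d\bx)\sum_{\text{disk holes}}\delta_{\text{hole}},
\]
the filling has the law \ref{D2}, conditionally on the outside of the hole.

\begin{lem}\label{perim}
Restrict $\bN_N$ to maps of area at most $b$ and fillings of area at least $a$. The mass of $\{l^2/N\notin[\eps,1/\eps]\}$ tends to $0$ with $\eps$, uniformly in $N$.
\end{lem}

\begin{proof}
Let $A$ be the area of the filling, and condition on an outside of area at most $b$. By \ref{D2},
\begin{align*}
\mathbb P(A\ge a)&\le C\sqrt\eps\;\mathbb E[A;A\le1]&&\text{if }l^2/N\le\eps,\\
\mathbb P(A\le b)&\le Ce^{-c2^j}\,\mathbb E[A;A\le C2^j]&&\text{if }l^2/N\in[2^j,2^{j+1}],\ j\ge0 .
\end{align*}
The areas of the fillings of a map add up to at most its area. So the two masses are bounded by $C\sqrt\eps\,\bB_N(\area^{k+1};\area\le b+1)$ and $Ce^{-c2^j}\bB_N(\area^{k+1};\area\le C2^j)$. By \eqref{BC}, the last factor grows polynomially in $2^j$, uniformly in $N$.
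\end{proof}

Thus a filling of macroscopic area converges along subsequences to a Brownian disk $B$. Its inclusion in the map converges to a $1$-Lipschitz map $\jmath:B\to X$, where $X$ is the limit of the map. Boundary vertices of a hole are at distance $r+o(1)$ from $\bx$, so $f\circ\jmath=d_B(\cdot,\partial B)$.

A path that starts from a vertex of the hole and is shorter than the distance to the boundary stays in the hole. Hence $\jmath$ is injective, open, area-preserving and locally isometric on the interior of $B$. The image of the interior is connected, and it is closed in $\{f>0\}$ by compactness. It is therefore a component of $\{f>0\}$.

\subsection{Proof of Proposition~\ref{markov}}

\paragraph{Step 1. The limit is a surface.} We use the normalized measures $\area^2e^{-\area}\bB_N$ and sample a sequence $x_1,x_2,\dots$ of independent points. For each finite set $I$ of indices, each radius $r$ and each index $i$, we record whether the hole of $(x_I,r)$ that contains $x_i$ is a disk, and if so its filling. Passing to a subsequence, we may assume that these countably many data converge almost surely together with $\q_N\to X$. By Lemma~\ref{systole}, we may also assume that the systoles stay above a random $\delta>0$.

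Let $y_N\to y\in X$ and $\eps<\delta/10$. All loops in the $\eps$-ball around $y_N$ are contractible. Each boundary curve of a regular neighborhood of this ball therefore bounds a disk. One of these disks contains the ball, as otherwise the ball would carry $\pi_1(\cS)\ne1$. Let $\lambda_N$ be the boundary of that disk and $\lambda$ a subsequential Hausdorff limit of $\lambda_N$.

Take $r<\eps/2$ and $x_I$ within Hausdorff distance $r/4$ of $\lambda$. For infinitely many $N$, the set $Y$ is connected, contains $\lambda_N$, and stays at a macroscopic distance from $y_N$. The hole containing $y_N$ is then a disk. So $y$ has a neighborhood that is the interior of a Brownian disk.

Hence $X$ is a closed surface, and by Lemma~\ref{rigid} these charts give it a conformal structure. Small loops are contractible both in $X$ and, uniformly in $N$, in $\q_N$. Replacing loops by nearby loops thus defines mutually inverse homomorphisms between $\pi_1(\q_N)$ and $\pi_1(X)$ for large $N$. It follows that $X$ is homeomorphic to $\cS$.

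\paragraph{Step 2. Admissible components.} By these isomorphisms, $D$ is admissible if and only if the following holds for some $\eps>0$ and all large $N$: for the radius $r-\eps$, the set $Y$ is connected and all loops in the hole that approximately contains $D$ are contractible.

In this case, the hole for the radius $r$ has a connected complement, and each of its simple loops bounds a disk. That disk lies in the hole, as otherwise the hole would carry $\pi_1(\cS)$. So the hole is a disk and $D$ is the image of the interior of a Brownian disk $B$.

We claim that $\jmath$ is injective on $\partial B$. Otherwise, some crosscut of $B$ is mapped to a Jordan curve, which is contractible and thus separates $X$. The connected set $\{f<0\}$ lies on one side, and its closure contains $\partial D$. Consider the half of $B$ that is mapped to the other side. Its boundary arc is mapped into the intersection of the curve with $\partial D$, a single point. This is impossible, because a conformal map cannot be constant on a boundary arc. This proves \ref{M1}.

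\paragraph{Step 3. Resampling.} Under $\bN_N$, parametrize the boundary of the hole from a uniform oriented edge, and replace the filling by an independent one. This gives a symmetric measure on pairs. Restrict it to $l^2/N\in[\eps,1/\eps]$ and outsides of area at most $1/\eps$. It then has bounded mass, as in Lemma~\ref{perim}, and it is tight. We take a subsequential limit and let $\eps\to0$.

The discrete criterion of Step 2 is unaffected by the replacement, so $D$ is admissible if and only if $D'$ is. On this event, both marginals equal $\bN$, by Step 2 and Lemma~\ref{perim}. By \ref{D2}, the new disk is a free Brownian disk given the first configuration.

It remains to compare the outsides. Take two outside vertices whose distance in $\q_N$ tends to $0$. If a geodesic between them meets the boundary of the hole, its first and last visits have asymptotically equal boundary parameters, because $\jmath$ is injective. These two visits are then close in the new filling. So the distance between the two vertices tends to $0$ in $\q_N'$ as well. By symmetry, the identity on the outside converges to a homeomorphism $X\setminus D\to X'\setminus D'$, which has the properties listed in \ref{M2}. \qed

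\section{The field of a Markov surface}\label{secfield}

In this section and the next, $\bB$ is any Markov measure.

\subsection{Conformal welding}

By \eqref{cover}, the admissible components obtained from a sequence of independent points cover $X$. By \ref{M1} and Lemma~\ref{rigid}, they form a conformal atlas, and the resulting conformal structure does not depend on the sequence. The same lemma shows that the homeomorphism of \ref{M2} is conformal off $\partial D$.

We next show that $\partial D$ is conformally removable, by an argument of \cite{MS21}. Let $\iota:\ol\D\to\ol D$ be the embedding given by \ref{D1}, read in a chart that contains $\ol D$. By Koebe's theorem, the image of $B(z,\frac{1-|z|}2)$ contains a ball of radius $c(1-|z|)|\iota'(z)|$. Comparing areas by \ref{D5}, we get $|\iota'(z)|\le C(1-|z|)^{\beta'-1}$ for some $\beta'>0$. So $D$ is a H\"older domain. By \cite{JS00}, a homeomorphism that is conformal off $\partial D$ is then conformal everywhere.

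Write $O$ for the first configuration in \ref{M2}. We can now restate the Markov property as follows.

\begin{framed}
The measure $\bN$ is the image of $\bN(dO)\,\bQ_{\ell(O)}(d\psi)$ under the welding of $(\ol\D,\psi)$ into the outside of $O$, along boundary length. The welding is unique. The welded conformal surface and the map $\iota$ depend only on $(O,\psi_\partial)$.
\end{framed}

\subsection{The field given the conformal class}

\begin{prop}\label{field}
There is a measure $m_0$ on $\mathcal M$ such that $\bB=\int m_0(d\tau)\,\LF_{g_\tau}$. The conformal class and the field are determined by the metric measure space.
\end{prop}

\begin{proof}
We identify $X$ with $(\cS,g_\tau)$ by a conformal map chosen according to Haar measure. Condition on $(O,\psi_\partial)$ and on this map. Then $\iota$ is deterministic, and $\psi$ is a Dirichlet GFF plus a smooth function. Transported to $D\subset\cS$, it gives a field whose LQG measure and metric are locally those of $X$. By \ref{D3}, the fields obtained from different components agree on overlaps. They define a field $\phi$ on $\cS$ with $X=(\cS,d_\phi,\mu_\phi)$. We disintegrate $\bB$ with respect to $\tau$, and write $\Lambda$ for the $\sigma$-finite law of $\phi$ given $\tau$, and $g=g_\tau$.

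\paragraph{Invariance under resampling.} Let $K\subset\cS$ be a smooth closed disk. Let $\mathsf R_K$ be the kernel that replaces $\phi$ in $K$ by a new Dirichlet GFF, plus the solution of $\Delta_gu+Q\kappa_g=0$ with the boundary values of $\phi$. This rule is conformally covariant and preserves Liouville measures. By the framed statement, it preserves $\bN$ restricted to $\{K\subset D\}$.

The $\mu^{\otimes k}$-measure of the set of $\bx$ for which an admissible component contains $K$ depends only on the field outside $K$. By \eqref{cover}, it is positive for some $(k,r)$. Hence $\mathsf R_K$ preserves $\Lambda$. For almost every $\tau$, this holds for all the disks of a fixed finite family whose interiors cover $\cS$.

\paragraph{Absolute continuity.} Call an open set $U$ \emph{good} if $\Lambda\ll\LF_g$ on the $\sigma$-field generated by $\phi|_U$. The empty set is good. We claim that if $U$ is good and $\ol V\subset U\cup\operatorname{int}K$, then $V$ is good.

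Take $\chi\in C_c^\infty(U)$ equal to $1$ near $\ol V\setminus\operatorname{int}K$. Let $\mathsf H\phi$ be $\phi$ with its restriction to $K$ replaced by the harmonic extension of its trace. This is defined almost everywhere for both measures. The function $\mathsf H((1-\chi)\phi)$ has zero boundary values near $\ol V\cap\partial K$, so it agrees on $V$ with an element of $H_0^1(K)$. By the Cameron--Martin theorem, the law $\mathsf R_K(\phi,\cdot)$ restricted to $V$ is equivalent to that of $\mathsf H(\chi\phi)$ plus a Dirichlet GFF in $K$. The latter law depends only on $\phi|_U$. As both measures are invariant under $\mathsf R_K$, the claim follows. By induction over the covering disks, $\cS$ is good.

\paragraph{Conclusion.} By invariance under $\mathsf R_K$, the measures $\Lambda$ and $\LF_g$ have the same Radon--Nikodym derivative under a shift by a smooth function supported in $\operatorname{int}K$. By a partition of unity, $d\Lambda/d\LF_g$ is invariant under all smooth shifts, including constants. The Gaussian zero--one law shows that it is constant.
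\end{proof}

For the projective plane, $\mathcal M$ is a point and Theorem~\ref{charac} is proved.

\section{The modulus of a Markov surface}\label{secmod}

We now assume that $h\ge1$.

\subsection{Slices and determinants}

We consider two marked surfaces: $\cS$ with one point $p$, and $\ol\D$ with the points $w_1,w_2,w_3$. On the disk, all objects are the reflection-invariant objects of the double, so vector fields are tangent to the boundary. Let $W$ be $T_p\cS$ in the first case, and the sum of the three tangent lines to the circle in the second.

A \emph{slice} is a smooth family of metrics $(g_t)$, indexed by a ball $U\subset\R^d$ and constant near the marked points, that gives a chart of the Teichm\"uller space of the marked surface. For the disk, $d=0$. The operator
\[
A(\xi,s)=\Big(\mathcal L_\xi J_t+\sum_is_i\partial_iJ_t,\ \ \xi|_{\text{marked points}}\Big)
\]
is then invertible. Let $B$ be equal to $P$ on $(\ker P)^\perp$, and to an isometry from $\ker P\oplus\R^d$ onto $\ker P^*\oplus W$. Then $AB^{-1}$ is a finite rank perturbation of the identity, and we set
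\[
\rho=\det{}'(P^*P)^{1/2}\,|\det(AB^{-1})| .
\]
On the disk, we write $A'$ and $\rho'$ for these objects.

To \emph{read} a measure on pointed surfaces in a slice means to sum over all conformal identifications of the pointed surface with some $(\cS,g_t,p)$. The Schur complement that computes $\det(AB^{-1})$ sends $(\xi,s)\in\ker P\oplus\R^d$ to the induced motions of the conformal class and of the marked point. So $|\det(AB^{-1})|\,dt$ is $d\tau\,v_g(dp)$ divided by the Haar measure of $\mathrm{Aut}(g)$. Hence $\bP(dX)\mu(dp)$ reads, up to a constant factor, $\rho(t)\,dt\,\LF^p_{g_t}$.

The following three lemmas are proved in Appendix~\ref{app}. The first is classical, and the second is the free field case of Segal's gluing rule \cite{GKRV21}.

\begin{lem}\label{weyl}
The measures $\rho\,\LF_g^p$ and $\rho'\,\LF^w_g$ are invariant under $(g,\phi)\mapsto(e^{2\omega}g,\phi-Q\omega)$ and under diffeomorphisms fixing the marked points.
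\end{lem}

\begin{lem}\label{local}
Let $K$ be a smooth closed disk in the interior of either surface, away from the marked points. Let $g$ and $\tilde g$ agree outside a compact subset of $\operatorname{int}K$. For the field outside $K$, the Liouville measure of $\tilde g$, with or without marked points, has a density $R_K(\tilde g,g)$ with respect to that of $g$. This density depends only on the trace on $\partial K$ and, smoothly, on the two metrics in $K$. Its logarithm is a continuous polynomial of degree two in the harmonic extension of the trace, taken modulo constants and restricted to a compact subset of $\operatorname{int}K$.
\end{lem}

\begin{lem}\label{trace}
Let $(g_t)$ be a slice that is constant outside a compact subset of an open set $V\not\ni p$. Identify $V$ with a relatively compact open subset of $\D$. Let $(g'_\eps)$ be a smooth path of metrics on $\ol\D$, equal to $g_{t+(\eps,0,\dots,0)}$ on $V$ and constant elsewhere. Denote $\partial_\eps|_{\eps=0}$ by a dot. On sections of $E$ supported in $V$, the operator $T=\dot AA^{-1}-\dot A'A'^{-1}$ has a smooth kernel, and
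\[
\Tr T=\partial_1\log\rho-\dot\rho'/\rho' .
\]
\end{lem}

\subsection{Integration by parts}

Fix a smooth closed disk $K\subset\cS\setminus\{p\}$. The cotangent space of Teichm\"uller space consists of quadratic differentials with at most a simple pole at $p$, and a nonzero one cannot vanish on $K$. So each pointed conformal class lies in a slice that is constant outside a compact subset of $\operatorname{int}K$. We fix such a slice, extending smoothly to $\ol U$.

By Proposition~\ref{field}, $\bB(dX)\mu(dp)$ reads $m(dt)\,\LF^p_{g_t}$ for some measure $m$. This measure is finite, because $\bB$ is finite on $\{1\le\area\le2\}$.

\begin{prop}\label{modulus}
The measure $m$ is a multiple of $\rho(t)\,dt$.
\end{prop}

We may assume that $m\ne0$. We fix $t_0\in U$ and show that $m/\rho$ is a multiple of Lebesgue measure near $t_0$.

\paragraph{Step 1. A test function.} Draw $(t,\phi)$ from $m(dt)\LF^p_{g_t}$, and $(\bx,D)$ as in $\bN^{k,r}$ with $p\notin\ol D$. Let $\iota:\ol\D\to\ol D$ be the $g_t$-conformal map that sends the $w_i$ to three independent uniform points of $\partial D$. We call the resulting measure $\bN^\bullet$. The framed statement of Section~\ref{secfield} applies to it, the point $p$ being part of the outside.

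On $\{K\subset D\}$, let $y$ consist of the field outside $K$, of $(\bx,D)$ and of the three boundary points. By \ref{D1} and \ref{D3}, the rule for sampling $(\bx,D)$ and these points involves only the field outside $K$, and not $t$. By Lemma~\ref{local}, the law of $(t,y)$ therefore has the form
\begin{equation}\label{side2}
m(dt)\,R_t(y)\,\mathbf n(dy),\qquad R_t=R_K(g_t,g_{t_0}).
\end{equation}
The map $\iota$ is a function of $(t,y)$, smooth in $t$.

Let $F$ be the indicator that $\mu(\cS\setminus D)\le L$ and that $\cS\setminus\ol D$ contains a noncontractible annulus of modulus at least $1/L$. It depends only on $O$ in the first description, and only on $y$ in the second. By \eqref{cover}, we can choose $k$, $r$, $L$ and a nonnegative $\theta_0\in C_c^\infty(\D)$ such that the event
\[
\{F=1,\ \theta_0=1\text{ on }\iota^{-1}(K)\}
\]
has positive $\mathbf n$-measure at $t=t_0$.

The surface $\cS\setminus\{p\}$ is hyperbolic. By the theorems of Montel and Hurwitz, the pairs $(t,\iota)$ for which two given points of $K$ lie in $\iota(\operatorname{supp}\theta_0)$ form a relatively compact family for smooth convergence on compact sets, with injective limits. So, if $Z$ is a fine enough finite net of $K$, the function
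\[
\theta(\iota)=\prod_{z\in Z}\theta_0(\iota^{-1}(z))
\]
vanishes unless $K\subset\iota(D_0)$, where $D_0$ is a fixed disk relatively compact in $\D$. Our test function is $F\,G$, with $G(t,\iota)=u(t)\theta(\iota)$ and $u\in C^1_c(U)$.

Let us record the integrability that we need. Suppose that $F=1$ and $K\subset D$. The points $\bx$ then contribute a mass at most $L^k$. By compactness of the family of noncontractible annuli, $\cS\setminus D$ contains one of finitely many fixed balls, which thus has area at most $L$. Under $\LF^p_{g_t}$, the constant mode has weight $e^{(\gamma+2Q(h-1))c}dc$, with a positive exponent, and multiplicative chaos has all negative moments. So this event has finite measure, uniformly in $t$.

By Fernique's theorem, the squared $H^{-1}$ norm of $\phi$ modulo constants has small exponential moments on this event. Harmonic extensions, in $K$ or in $D$, are conditional expectations of mollifications of $\phi$, up to bounded terms. By Jensen's inequality, they inherit these moments on compact sets. This justifies all the differentiations under the integral below. In particular,
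\[
\mathsf w(t)=\int\theta\,F\,R_t\,d\mathbf n
\]
is of class $C^1$, and $\mathsf w(t_0)>0$.

\paragraph{Step 2. A deterministic deformation of the disk.} Let $\nu$ be a smooth section of $E$ supported in a fixed compact subset of $\D$. Choose a path of metrics $g'_\eps$ on $\ol\D$, equal to the hemisphere metric near the boundary, such that $J'_0$ is the standard structure and $\dot J'=\nu$.

By Lemma~\ref{local}, the law of $\psi_\partial$ under $\rho'_\eps\LF^w_{g'_\eps}$ has a density $R'_\eps$ with respect to its law at $\eps=0$. It is $\rho'_\eps/\rho'_0$ times a Gaussian conditional expectation of a density from that lemma, so its logarithm is again a continuous polynomial of degree two. By Lemma~\ref{weyl}, it depends only on the conformal classes. Hence
\[
\sigma(\nu)=\dot R'
\]
is a function of $\psi_\partial$ that depends only on $\nu$. It is linear and continuous in $\nu$.

Let $b_\eps$ be the diffeomorphism of $\ol\D$ that fixes the $w_i$ and satisfies $b_\eps^*J_0'=J'_\eps$. Suppose that $\psi_\partial$ has law $R'_\eps\bQ_\ell$. By Lemma~\ref{weyl}, the image of its length measure by $b_\eps$ is distributed as the length measure under $\bQ_\ell$. This holds for every $\ell$, because $R'_\eps$ is invariant under adding constants to the field.

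By uniqueness of the welding, using this image measure amounts to keeping the welded surface and replacing its conformal structure in $D$ by $\iota_*J'_\eps$. For small $\eps$, the new structure equals $a_\eps^*J_{t_\eps}$, for a unique $t_\eps$ near $t$ and a unique diffeomorphism $a_\eps$ near the identity that fixes $p$. They depend smoothly on the data \cite{EE69}. The new uniformizing map is $\iota_\eps=a_\eps\circ\iota\circ b_\eps^{-1}$. The Markov property therefore gives
\[
\bN^\bullet\big(F\,G(t,\iota)\big)=\bN^\bullet\big(F\,G(t_\eps,\iota_\eps)\,R'_\eps\big).
\]
Write $\mathsf D_\nu$ for the derivative along $(t_\eps,\iota_\eps)$ at $\eps=0$. We obtain
\begin{equation}\label{ibp}
\bN^\bullet\big(F\,(\mathsf D_\nu G+\sigma(\nu)\,G)\big)=0 .
\end{equation}
The same identity holds when $G$ is multiplied by a smooth function of $(t,\iota)$. Differentiating the relations that define $a_\eps$ and $b_\eps$, we also get
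\begin{equation}\label{velo}
(\dot a,\dot t)=A^{-1}(\iota_*\nu,0),\qquad\dot b=A'^{-1}(\nu,0).
\end{equation}

\paragraph{Step 3. A deformation that depends on the surface.} We want to use \eqref{ibp} with the random section
\[
\nu_*=\iota^*\partial_1J_t ,
\]
which is supported in $D_0$ when $G\neq0$. Let $(e_j)$ be a real Fourier basis of sections on a square containing $\D$, multiplied by a cutoff in $C^\infty_c(\D)$ equal to $1$ near $\ol D_0$. Let $c_j(t,\iota)$ be the Fourier coefficients of $\nu_*$, so that $\nu_*=\sum_jc_je_j$. They decay faster than any power, uniformly on the support of $G$. We apply \eqref{ibp} to $\nu=e_j$ and to $c_jG$, and sum over $j$:
\begin{equation}\label{ibp2}
\bN^\bullet\Big(F\,\Big(\mathsf D_{\nu_*}G+\sigma(\nu_*)\,G+G\sum_j\mathsf D_{e_j}c_j\Big)\Big)=0 .
\end{equation}
To compute the three terms at a given $(t,\iota)$, we choose $g'_\eps$ equal to $\iota^*g_{t+(\eps,0,\dots,0)}$ near the support of the cutoff. This is allowed because $\sigma$ depends only on $\nu$.

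For $\nu=\nu_*$, equation \eqref{velo} gives $\dot a=0$ and $\dot t=(1,0,\dots,0)$. So the domain $D$ and its three boundary points do not move, and
\[
\mathsf D_{\nu_*}G=\partial_1G ,
\]
the derivative being taken at fixed $y$.

By Lemma~\ref{local}, changing the metric in $\iota^{-1}(K)$ on the disk produces the same density as changing it in $K$ on $\cS$. Given $(O,\psi_\partial,t,\iota)$, the field in $D$ has the same law as under $\LF^w_{g'_0}$ given $\psi_\partial$. Therefore
\[
\sigma(\nu_*)=\dot\rho'/\rho'+\bN^\bullet\big(\partial_1\log R_t\ \big|\ O,\psi_\partial,t,\iota\big).
\]

Finally, for an arbitrary $\nu$, we differentiate $\iota_\eps^*(\partial_1J)_{t_\eps}$ and use \eqref{velo}:
\[
\mathsf D_\nu\nu_*=\iota^*\Big(\mathcal L_{\dot a}\partial_1J+\sum_i\dot t_i\,\partial_i\partial_1J\Big)-\mathcal L_{\dot b}\,\nu_*=T\nu ,
\]
where $T$ is the operator of Lemma~\ref{trace}. Its kernel is smooth, uniformly on the support of $G$. So the series in \eqref{ibp2} converges uniformly, and
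\[
\sum_j\mathsf D_{e_j}c_j=\Tr T=\partial_1\log\rho-\dot\rho'/\rho' .
\]

\paragraph{Step 4. Conclusion.} The two terms $\dot\rho'/\rho'$ cancel. Since $FG$ is a function of $(O,\psi_\partial,t,\iota)$, we may drop the conditional expectation, and \eqref{ibp2} becomes
\[
\bN^\bullet\big(F\,(\partial_1G+G\,\partial_1\log(\rho R_t))\big)=0 .
\]
By \eqref{side2}, this reads $\int\partial_1(\rho\,u\,\mathsf w)\,\rho^{-1}\,dm=0$. Every $C^1$ function supported near $t_0$ has the form $\rho\,u\,\mathsf w$. So $\partial_1(m/\rho)=0$ near $t_0$ in the sense of distributions. The same holds for the other coordinates, which proves Proposition~\ref{modulus}. \qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{charac}]
By Proposition~\ref{modulus}, the pointed versions of $\bB$ and $\bP$ are proportional above each slice. The moduli space of $(\cS,p)$ is connected \cite{EE69}, so the factor is the same everywhere. We conclude by dividing by the area and forgetting the point.
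\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{markov} and Theorem~\ref{charac}, every subsequential limit of $\bB_N$ has the form $C\,\bP$. Its area is distributed as $\frac{p_h}8a^{5(h-1)/2-1}da$. So $\bP_1$ is finite and $C$ does not depend on the subsequence. The random map of the theorem is drawn from $\bB_N$, weighted by $\area\cdot\mathbf 1_{a\le\area\le b}$. Rescaling it to unit area gives the stated limit. The last assertion is part of Proposition~\ref{field}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{laws}]
When the curvature is constant, $\int\kappa_g\phi_0\,dv_g=0$. The change of variable $a=e^{\gamma c}\mu_{\phi_0}(\cS)$ gives the law of the field, as well as (\textit{i}) and (\textit{iii}).

For (\textit{ii}), scale the flat Klein bottle to unit area and write $\eta=\eta(2is)$. Its orientation cover is a torus with sides $2\sqrt s$ and $1/\sqrt s$, whose Laplacian has determinant $4s\,\eta^4$. The modes that do not depend on $y$ contribute the factor $4s$. The Klein bottle keeps half of the other modes, together with those of a circle of length $\sqrt s$. Hence $\det'\Delta=s\,\eta^2$.

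On the torus, $P^*P$ is a multiple of two copies of the Laplacian. Multiplication by $J$ exchanges the invariant and the anti-invariant vector fields. So, on the Klein bottle, $\det'(P^*P)$ is proportional to $s\,\eta^4$. Moreover, $\mathrm{vol}(\mathrm{Aut})$ is proportional to $\sqrt s$, and $d\tau$ to $ds/s$. The density is therefore proportional to
\[
\frac{\sqrt s\,\eta^2}{\sqrt s}\cdot\frac1{\sqrt s\,\eta}\cdot\frac1s=s^{-3/2}\eta(2is).
\]
To normalize it, we use Euler's expansion $\eta(iy)=\sum_{n\ge1}\big(\frac{12}n\big)e^{-\pi n^2y/12}$. The Mellin transform of this function is $\Gamma(z)(12/\pi)^zL(2z)$, where $L$ is the Dirichlet series of the character $\big(\frac{12}\cdot\big)$. Since $L(-1)=-2$, we get $\int_0^\infty s^{-3/2}\eta(2is)\,ds=2\pi\sqrt{2/3}$.
\end{proof}

\begin{rem}
Here is a check, which is not used above. If the constants are kept, $|\bP_1|$ equals $1/(4\gamma)$ times the last integral. For the torus, it equals $1/(4\gamma)$ times the integral of $(\operatorname{Im}\tau)^{-3/2}|\eta(\tau)|^2$ over the modular domain, whose classical value is $\pi/(3\sqrt6)$. The ratio of the two masses is $12$. This is also the ratio of the enumeration constants $3/2$ and $1/8$ of the Klein bottle and the torus in \cite[Table 1]{Bet22}.
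\end{rem}

\appendix
\section{The three lemmas on determinants}\label{app}

\begin{proof}[Proof of Lemma~\ref{weyl}]
Set $I=\frac1{24\pi}\int(|d\omega|^2+2\kappa_g\omega)\,dv_g$. We use the anomaly formulas of \cite{Pol81,Alv83,DP88}. When $g$ becomes $e^{2\omega}g$, the factor $(\det'\Delta/\mathrm{vol})^{-1/2}$ is multiplied by $e^I$. The factor $\det'(P^*P)^{1/2}$, taken with the volume elements of $\ker P$ and $\ker P^*$, is multiplied by $e^{-26I}$. These formulas come from local heat kernel coefficients. They hold without orientability, and on the disk with our doubling convention.

The Cameron--Martin shift by $Q\omega$ contributes $e^{6Q^2I}$, and $1+6Q^2-26=0$. At the marked points, the volume element of $W$ and the density with respect to area or length vary by inverse factors. Invariance under diffeomorphisms is clear.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{local}]
Given the trace on $\partial K$, the law of the field outside $K$ is the same for both metrics. Up to the constant mode, the trace is Gaussian, with precision given by the sum $\mathsf N_g$ of the Dirichlet-to-Neumann operators of the two sides.

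Let $S_{K,g}$ be the minimum of the action $\frac1{4\pi}\int_K(|d\phi|^2+2Q\kappa_g\phi)\,dv_g$ with given boundary values. The difference $S_{K,\tilde g}-S_{K,g}$ is well defined for rough boundary values. It is a polynomial of the stated kind, and is invariant under constants by the Gauss--Bonnet formula. In particular, $\mathsf N_{\tilde g}-\mathsf N_g$ is smoothing. The Gaussian change of measure gives the density
\[
\Big(\frac{\det'\Delta_{\tilde g}/\mathrm{vol}_{\tilde g}}{\det'\Delta_g/\mathrm{vol}_g}\Big)^{-1/2}\Big(\frac{\det'\mathsf N_{\tilde g}}{\det'\mathsf N_g}\Big)^{1/2}e^{-(S_{K,\tilde g}-S_{K,g})} .
\]
The gluing formula of \cite{BFK92}, whose proof does not involve orientations, states that $\det'\Delta/\mathrm{vol}$ is the product of $\det'\mathsf N$, of the determinants of the two sides with Dirichlet conditions on $\partial K$, and of a constant that depends only on the metric near $\partial K$. The prefactor above thus equals $(\det\Delta_{K,\tilde g}/\det\Delta_{K,g})^{-1/2}$, which depends only on the metrics in $K$. Marking points only weights the measure by functions of the field outside $K$.
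\end{proof}

\begin{proof}[Proof of Lemma~\ref{trace}]
For $\nu$ supported in $V$, write $A^{-1}(\nu,0)=(\xi,s)$ and $A'^{-1}(\nu,0)=\zeta$. The vector $s$ is obtained by pairing $\nu$ with quadratic differentials, which are smooth in $V$. On $V$, we have $P(\xi-\zeta)=-\sum s_i\partial_iJ$. By elliptic regularity, $\nu\mapsto(\xi-\zeta,s)$ has a smooth kernel, and hence so has $T$.

We identify the spaces of vector fields, and those of sections of $E$, for different $\eps$. We do so by pointwise isometries $\alpha_\eps$ and $\beta_\eps$ that are the same on both surfaces and trivial where the metric is constant. This replaces $A$ by $\beta^{-1}A\alpha$. The terms in $\dot\beta$ cancel in $T$, and those in $\dot\alpha$ add the operator $\nu\mapsto P\dot\alpha(\xi-\zeta)$. The latter has zero trace by cyclicity, because $\xi=\zeta$ when $\nu$ is the image by $P$ of a vector field compactly supported in $V$. We may thus work in fixed Sobolev spaces, with fixed $L^2$ products.

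Let $P^{-1}$ denote the pseudo-inverse, and $\mathsf L=P^*P$. The dimension of $\ker P$ is constant, so the derivative of the zeta function of $\mathsf L$ is
\[
-\frac{2z}{\Gamma(z+1)}\int_0^\infty u^z\,\Tr\big(\dot Pe^{-u\mathsf L}P^*\big)\,du .
\]
The operator $\dot P$ is supported in $V$. So the traces on the two surfaces differ by $O(u^m)$ for all $m$ as $u\to0$, and they decay exponentially as $u\to\infty$. Subtracting and differentiating at $z=0$, we find that the logarithmic derivatives of $\det'(P^*P)^{1/2}$ on the two surfaces differ by
\begin{equation}\label{tr1}
\Tr\big(\dot PP^{-1}-\dot P'P'^{-1}\big).
\end{equation}

Next, write $B=P+\Sigma$ on either surface, where $\Sigma$ is a smooth choice of the finite rank isometry. The logarithmic derivative of $\det(AB^{-1})$ is $\Tr(\dot AA^{-1}-\dot BB^{-1})$, and
\[
\dot BB^{-1}-\dot PP^{-1}=\dot P\Sigma^*+\dot\Sigma P^{-1}+\dot\Sigma\Sigma^* .
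\]
Differentiating $P\Sigma^*=0$ and $\Sigma P^{-1}=0$ shows that the first two terms are off-diagonal with respect to the range of $P$ and its orthogonal complement. The trace of the third is half the derivative of the constant $\Tr\Sigma\Sigma^*$. So all three have zero trace, and the logarithmic derivative of $\det(AB^{-1})$ equals $\Tr(\dot AA^{-1}-\dot PP^{-1})$. Adding the difference of these quantities on the two surfaces to \eqref{tr1} gives $\Tr T$.
\end{proof}

\end{document}
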